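# Spectral curves of commutative subalgebras of the Weyl algebra are dense in moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus $g\ge1$ and every rank $r\ge 2$, the normalized spectral curves of rank $r$ commutative subalgebras of the first Weyl algebra are dense in $\mathcal M_{g,1}$ in the complex topology. A dense set of curves is realized by infinitely many pairwise non-conjugate subalgebras. We also give explicit families of smooth spectral curves with at least $g$ moduli, whose general member is Brill–Noether general. The operators come from curves on Painlevé surfaces, and the dense sets are obtained by deforming elliptic solitons.

## 1. Introduction

Let $A_1=\mathbb C[x][\partial]$. A commutative subalgebra $A\neq\mathbb C$ of $A_1$ has finite codimension in $\mathcal O(C\setminus q)$ for a unique smooth projective pointed curve $(C,q)$, its *normalized spectral curve*. The *rank* of $A$ is the greatest common divisor of the orders of its elements. It is the *true rank* if the centralizer of $A$ has the same rank.

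The basic questions are which curves occur, and in how many ways up to $\operatorname{Aut}A_1$. The following is known; see also the account in [GZ].

- Dixmier [D] found examples of genus one. Mironov [Mi] found hyperelliptic examples of every genus.
- Mokhov [Mo] found hyperelliptic examples of every genus and every rank $r\ge2$. Makar-Limanov [ML] proved that rank one forces genus zero.
- Berest conjectured that a generic equation $\Phi(L,M)=0$ of genus greater than one has finitely many orbits of solutions in $A_1$. Mironov and Zheglov [MZ] found infinitely many orbits for all elliptic curves, and for a two-parameter family of hyperelliptic curves in each genus. Davletshina and Mironov [DM] did so for the generic curve of genus two.
- Allowing rational coefficients, Oganesyan [Og] realized all curves of genus two and obtained partial results in genus three.

To my knowledge, all previous examples in $A_1$ of geometric genus $g\ge2$ are hyperelliptic, and lie in families whose number of moduli is bounded independently of $g$.

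Let $\mathrm{Hyp}_g\subset\mathcal M_{g,1}$ be the locus of curves $w^2=z^{2g+1}+\cdots$ marked at infinity. "Dense" always refers to the complex topology.

**Theorem 1.** *Let $g\ge1$. Each of the following properties holds for a dense set of $(C,q)\in\mathcal M_{g,1}$, and for a dense set of $(C,q)\in\mathrm{Hyp}_g$.*

*(a) Some subalgebra of finite codimension in $\mathcal O(C\setminus q)$ embeds in $A_1$ with true rank two and constant leading coefficients.*

*(b) Some subalgebra $A$ of finite codimension in $\mathcal O(C\setminus q)$ has, for every $r\ge2$, an embedding $j_r:A\to A_1$ of true rank $r$. For $r\ge3$ the operators have constant leading coefficients, and the subalgebras $j_r(A)$ are pairwise non-conjugate under $\operatorname{Aut}A_1$.*

**Corollary 2.** *Let $g\ge1$.*

*(a) For a dense set of $(C,q)\in\mathcal M_{g,1}$, the whole ring $\mathcal O(C\setminus q)$ embeds in $\mathbb C(x)[\partial]$ with rank two. In particular, $\mathbb C(C)$ embeds in the Weyl skew field.*

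*(b) For a dense set of $(c_0,\dots,c_{2g})\in\mathbb C^{2g+1}$, the equation $M^2=L^{2g+1}+c_{2g}L^{2g}+\dots+c_0$ is solved by commuting monic operators of orders $4$ and $4g+2$ with rational coefficients.*

*(c) For a dense set of Riemann surfaces $C$ of genus $g$, some irreducible equation $\Phi(L,M)=0$ with Riemann surface $C$ has infinitely many orbits of commuting solutions in $A_1$.*

Thus Berest's finiteness statement fails over every nonempty open subset of the moduli space, in every genus greater than one.

**Theorem 3.** *For every $g\ge1$ and $r\ge2$ there is an explicit irreducible family of smooth pointed curves of genus $g$ for which the whole ring $\mathcal O(C\setminus q)$ embeds in $A_1$, with true rank $r$ and constant leading coefficients. Its image in $\mathcal M_{g,1}$ has dimension at least $g$. Its general member is Brill–Noether general, hence non-hyperelliptic if $g\ge3$.*

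I do not prove that every curve occurs. Also, the subalgebras in Theorem 1 need not be integrally closed.

**Method.** Sections 2–4 show that suitable complete curves on a surface $S_\epsilon$, $\epsilon\ne0$, give commutative subalgebras of $A_1$. In the simplest case, $S_\epsilon$ is a partial compactification of Okamoto's space [Ok] for the first Painlevé equation. At $\epsilon=0$ these curves become the tangential covers of an elliptic curve studied by Krichever [Kr2] and Treibich–Verdier [TV]. Such covers are dense in moduli; see [CPP, GK]. Section 5 proves this density with the transversality we need, and Section 6 deforms the covers to $\epsilon\neq0$ without changing their genus.

## 2. The surfaces and their curves

Give $K,X,Y$ the weights $1,2,3$. Let $U$ be the affine surface
$$Y^2+(a_1X+a_3)Y=4X^3+a_2X^2+a_4X+a_6+K(b_1X^2+b_3X+b_5).\tag{1}$$
Let $V$ be its closure in $\mathbb P(1,1,2,3)$, with the point at infinity $X=Y=0$ removed. Then $V\setminus U$ lies in the chart $XY\ne0$, which has coordinates
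$$u=-X/Y,\qquad v=uK,\qquad \xi=u^2X\neq0 .$$
Here $X=\xi/u^2$ and $Y=-\xi/u^3$, and (1) becomes $\xi^2(1-4\xi)=u\cdot(\text{a polynomial})$. So $V\setminus U$ is the affine line $u=0$, $\xi=1/4$. The surface $V$ is smooth along this line, with local coordinates $u,v$.

Let $S$ be the blow-up of $V$ at $(u,v)=(0,1)$. Let $D$ be the exceptional curve and $Q$ the strict transform of $u=0$. Near $Q\cup D$, the function
$$k=K+Y/X=(v-1)/u$$
is a morphism to $\mathbb P^1$ with polar divisor $Q$. The functions $1/X=u^2/\xi$ and $Y/X^2=-u/\xi$ are regular there and vanish on $Q\cup D$.

For $\lambda\in\mathbb C$, the divisor $\{X=\lambda\}\subset U$ is therefore closed in $S$. Define a rank two bundle $\mathcal G_\lambda$ on $S$ as follows. Away from $X=\lambda$ it has basis $e_0,e_1$. On $U$ it has basis
$$e_0,\qquad (e_1-Ye_0)/(\lambda-X).$$

**Definition.** A complete effective Cartier divisor $\Gamma\subset S$ is *admissible* if $\Gamma\cap Q$ is a single reduced point $q$ and $H^0(\Gamma,\mathcal G_\lambda(-q))=0$ for some $\lambda$.

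In that case $q$ is a smooth point of $\Gamma$, with local parameter $1/k$. By semicontinuity, the vanishing holds for all but finitely many $\lambda$.

For $N\ge1$, a *Du Val polynomial of weight $N$* is a linear combination $F$ of the monomials $K^iX^jY^e$ of weight at most $N$, with $e\le1$, such that:

- the coefficient of $K^N$ is $1$;
- $u^NF$ vanishes to order at least $N-1$ at $(u,v)=(0,1)$.

The closure of $\{F=0\}$ misses the removed point, so its strict transform $\Gamma_F\subset S$ is complete. These curves are analogues of the Du Val curves of [ABFS].

**Lemma 4.** *(i) For each $c\in\mathbb C^N$ there is a unique Du Val polynomial of weight $N$ in which $K^{N-i}$ has coefficient $c_i$ for $1\le i\le N$. It depends polynomially on $(a,b,c)$.*

*(ii) Every $\Gamma_F$ is admissible, connected, and of arithmetic genus $N$.*

*(iii) If $U$ is smooth, then $\Gamma_F$ is smooth for general $c$.*

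*Proof.* (i) Expand $u^NF=\sum_{j\ge0}u^jF_j(v)$. The vanishing condition says that $(v-1)^{m-1}$ divides $F_{N-m}$ for $2\le m\le N$.

There is exactly one monomial $K^iX^jY^e$ of weight $m$ for each $i\in\{0,\dots,m-2,m\}$. It contributes $u^{N-m}(\gamma v^i+O(u))$ with $\gamma\ne0$. Hence the conditions for $m=N,N-1,\dots,2$ successively determine the coefficients with $i\le m-2$.

(ii) The polynomial $F_0$ is monic of degree $N$ and has no $v^{N-1}$ term. So
$$F_0=(v-1)^{N-1}(v+N-1).$$
Thus the multiplicity at $(0,1)$ is exactly $N-1$, and $\Gamma_F\cap Q$ is the reduced point $v=1-N$. The $\Gamma_F$ form a relative Cartier divisor, proper and flat over the space of parameters $(a,b,c)$.

It suffices to prove
$$H^0(\Gamma_F,\mathcal G_0(-q))=0,\qquad H^0(\Gamma_F,\mathcal O(-q))=0,\qquad \chi(\mathcal O_{\Gamma_F}(-q))=-N.\tag{2}$$
These conditions are open in $(a,b,c)$. They are invariant under the weighted scaling of $K,X,Y$, for which $a_i,b_i,c_i$ have weight $i>0$. So it suffices to check them at $a=b=c=0$.

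There $\xi=1/4$ and $u^NF=F_0(v)$. Forgetting $K$ gives a finite map $\pi$ from $\Gamma_F$ to the projective cubic $E:Y^2=4X^3$. Let $o$ be the point at infinity of $E$, and put $\mathcal N=\pi_*\mathcal O(-q)$. Over $E\setminus o$, this sheaf has basis $1,K,\dots,K^{N-1}$.

Over the smooth locus $\operatorname{Spec}\mathbb C[u]$ of $E$, the curve $\Gamma_F$ is the disjoint union of $\{v=1-N\}$ and $\{k^{N-1}=0\}$. So there
$$\mathcal N=u\,\mathbb C[u]\times\mathbb C[u,k]/(k^{N-1}).$$
The function $v+N-1$ is zero on the first component, and is the unit $N+uk$ on the second. Hence $\mathcal N$ has the basis
$$u,\qquad (v+N-1)k^j\quad(0\le j\le N-2).$$
These are polynomials in $K$ of degrees $0,\dots,N-1$, each with leading coefficient $u$. Filtering $\mathcal N$ by degree in $K$ therefore gives $N$ graded pieces, all isomorphic to $\mathcal O_E(-o)$. This proves the last two statements of (2).

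The bundle $\mathcal G_0$ is pulled back from the bundle $\mathcal G$ on $E$ defined by the same formulas. It remains to show that $H^0(E,\mathcal G(-o))=0$. A section has the form $\alpha e_0+\beta(e_1-Ye_0)/X$, where $\alpha,\beta\in\mathcal O(E\setminus o)$ and both $\beta/X$ and $\alpha-\beta Y/X$ vanish at $o$. No element of $\mathcal O(E\setminus o)$ has a simple pole at $o$. So the first condition makes $\beta$ constant, and the second then forces $\beta=0$ and $\alpha=0$.

(iii) The span of the Du Val polynomials of weight $N$ contains $1$ and $K$. The corresponding members of the linear system are $NQ+D$ and $(N-1)Q+\Gamma_K$. Since $\Gamma_K$ misses $D$, there are no base points outside $Q$. By Bertini's theorem, the general $\Gamma_F$ is smooth outside $q$. It is always smooth at $q$. ∎

## 3. From admissible curves to commuting operators

We treat a polynomial case and a trigonometric case together.

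- **(P)** $R=\mathbb C[x]$, $\ \delta=\sqrt\epsilon\,\frac d{dx}$, $\ \sigma(X)=\epsilon$.
- **(T)** $R=\mathbb C[t^{\pm1}]$, $\ x=t+t^{-1}$, $\ \delta=\sqrt\epsilon\,t\frac d{dt}$, $\ \sigma(X)=\epsilon(X^2-4)$.

Put $\tau=\frac12\,d\sigma/dX$ and $x'=\delta x$. In both cases
$$x'^2=\sigma(x),\qquad \delta x'=\tau(x),\qquad \sigma(x)-\sigma(X)=(x-X)(\tau(x)+\tau(X)).$$
Let $P=4X^3+\cdots$ be a cubic, divisible by $X^2-4$ in case (T). Let $S_\epsilon$ be the surface of Section 2 attached to
$$Y^2-\tau(X)Y=P(X)+K\sigma(X).\tag{3}$$

In this section and the next, $\epsilon\ne0$. Then $\sigma$ and $\tau$ have no common zero. The surface $S_\epsilon$ is smooth: at a singular point of (3) we would have $\sigma(X)=P(X)=0$ and $2Y=\tau(X)$, whence $\tau(X)=0$.

**Proposition 5.** *Let $\Gamma\subset S_\epsilon$ be integral and admissible, and let $A=\mathcal O(\Gamma\setminus q)$. There is an injective homomorphism $A\to R[\delta]$, $a\mapsto L_a$. If $a$ has a pole of order $n$ at $q$, then $L_a$ has order $2n$ in $\delta$ and constant leading coefficient.*

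*Proof.* **Step 1: a bundle on $S_\epsilon\times\operatorname{Spec}R$.** Put
$$f=P/\sigma,\qquad \kappa=f(X)+K,\qquad \bar Y=\tau(X)-Y,$$
so that $f$ is a polynomial and (3) reads $Y\bar Y+\sigma(X)\kappa=0$. Let $\psi,\psi'$ be a basis of a two-dimensional vector space over the function field of $S_\epsilon\times\operatorname{Spec}R$. Set
$$\phi_1=\frac{x'\psi'-Y\psi}{x-X},\qquad \phi_2=\frac{\bar Y\psi'+x'\kappa\psi}{x-X}.$$
Then
$$x'\phi_2-\bar Y\phi_1=\kappa(\tau(x)+\tau(X))\psi.\tag{4}$$
Let $\mathcal E$ be the sheaf generated by $\psi,\psi'$ away from the divisor $x=X$, and by $\psi,\psi',\phi_1,\phi_2$ on $U\times\operatorname{Spec}R$.

This sheaf is locally free. Indeed, the numerators of $\phi_1,\phi_2$ are given by the rows of
$$\begin{pmatrix}-Y&x'\\ x'\kappa&\bar Y\end{pmatrix},$$
whose determinant $\kappa(\sigma(X)-\sigma(x))$ is divisible by $x-X$. At a point with $x=X$, one of $x',Y,\bar Y$ is nonzero, because $\sigma$ and $\tau$ have no common zero. So locally one row has a unit entry, and the other row is a multiple of it modulo $x-X$. Thus $\mathcal E$ is locally generated by one $\phi_i$ and one of $\psi,\psi'$.

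Where $x'\ne0$, the elements $\psi,\phi_1$ form a basis over $U$. Hence
$$\mathcal E|_{S_\epsilon\times\{p\}}\cong\mathcal G_{x(p)}\qquad\text{whenever }x'(p)\ne0.\tag{5}$$

**Step 2: a connection.** Let $\delta$ act trivially on $\mathbb C(S_\epsilon)$, and define
$$\delta\psi=\psi',\qquad \delta\psi'=\phi_1+(f(x)+K)\psi.$$
In case (P) this is the classical linear equation associated with Painlevé I. Differentiating $(x-X)\phi_1$ and $(x-X)\phi_2$, and using (4) for the second, gives
$$\delta\phi_1=\phi_2+\frac{\tau(x)-\tau(X)}{x-X}\,\psi'+x'\,\frac{f(x)-f(X)}{x-X}\,\psi,$$
$$\delta\phi_2=\kappa\phi_1+\bar Y\,\frac{f(x)-f(X)}{x-X}\,\psi .$$
All coefficients are regular, so $\delta$ preserves $\mathcal E$ over $U$.

Near $Q\cup D$ we have
$$\delta\psi'=(k+f(x))\psi+\frac{1}{1-x/X}\Big(x\,\frac{Y}{X^2}\,\psi-\frac{x'}X\,\psi'\Big).\tag{6}$$
Only $k$ has a pole here, and only along $Q$. So $\delta$ preserves $\mathcal E$ over $S_\epsilon\setminus Q$. Since $\delta$ is linear over functions on $S_\epsilon$, the space
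$$M=H^0\big((\Gamma\setminus q)\times\operatorname{Spec}R,\ \mathcal E\big)$$
carries commuting actions of $A$ and $R[\delta]$.

**Step 3: $M$ is free over $R[\delta]$ with basis $\psi$.** This is the usual argument behind Krichever's correspondence [Kr1]. Put $s=1/k$. Expansion at $q$ embeds $M$ in
$$\widehat M=R((s))\psi\oplus R((s))\psi'.$$
Give $s^{-j}\psi$ order $2j$ and $s^{-j}\psi'$ order $2j+1$. By (6), $\delta^m\psi$ has order $m$ and leading coefficient $1$. So $L\mapsto L\psi$ is injective. Moreover, modulo $R[\delta]\psi$, every element of $M$ is congruent to one of negative order, that is, to an element of
$$M_0=H^0(\Gamma\times\operatorname{Spec}R,\ \mathcal E(-q)).$$

The $R$-module $M_0$ is finitely generated and torsion-free. For $p\in\operatorname{Spec}R$, the quotient $M_0/\mathfrak m_pM_0$ injects into $H^0(\Gamma\times\{p\},\mathcal E(-q))$. For general $p$ this group vanishes, by (5) and admissibility. Hence $M_0=0$ and $M=R[\delta]\psi$.

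Define $L_a$ by $L_a\psi=a\psi$. Then $L_aL_b\psi=bL_a\psi=ab\psi$, so $L_aL_b=L_{ab}$. Comparing leading terms gives the remaining assertions. ∎

In case (P) we have $R[\delta]=A_1$, so we already have an embedding of rank two.

## 4. All ranks and infinitely many orbits

The next proposition uses Mokhov's Chebyshev substitution [Mo]. Its last step adapts an argument of [MZ].

**Proposition 6.** *In case (T), the algebra $A$ of Proposition 5 has an embedding $j_r:A\to A_1$ of rank $r$ for every $r\ge2$. For $r\ge3$ the leading coefficients are constant. If $r\ne r'$ are both at least $3$, and $a,a'\in A$ have the same positive pole order, then $j_r(a)$ and $j_{r'}(a')$ are not conjugate. In particular, $j_r(A)$ and $j_{r'}(A)$ are not conjugate.*

*Proof.* **Step 1: the shape of $L_a$.** Let $a=cs^{-n}+\cdots$ with $c\neq0$. Write $\psi^{(0)}=\psi$ and $\psi^{(1)}=\psi'$, and give the monomial $t^is^{-j}\psi^{(e)}\in\widehat M$ weight $2i+2j+e$.

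Here $f$ is linear, $1/X=O(s^2)$ and $Y/X^2=O(s)$. By (6), $\delta$ is therefore the sum of an operator that does not raise weight and the $R((s))$-linear operator
$$\psi\mapsto\psi',\qquad \psi'\mapsto(s^{-1}+f(x))\psi,$$
which raises weight by at most one. With $H=\delta^2-f(x)$, it follows that
$$t^i\delta^eH^j\psi=t^is^{-j}\psi^{(e)}+(\text{terms of lower weight}).$$
The operators $t^i\delta^eH^j$, with $i\in\mathbb Z$, $e\in\{0,1\}$ and $j\ge0$, form a basis of $R[\delta]$. So $L_a-cH^n$ involves only those with $2i+2j+e<2n$. Consequently $L_a=\sum c_{ij}t^i\delta^j$ with $2i+j\le2n$, and the coefficients of $\delta^{2n}$ and $t^n$ are nonzero.

The involution $t\mapsto t^{-1}$, $\psi\mapsto\psi$, $\psi'\mapsto-\psi'$ of $\widehat M$ anticommutes with $\delta$ and fixes $a\psi$. Hence $L_a$ is invariant under $t\mapsto t^{-1}$, $\delta\mapsto-\delta$. It is therefore a linear combination of
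$$(t^i+t^{-i})\delta^{2m}\quad(i\ge0,\ i+m\le n)\qquad\text{and}\qquad(t^i-t^{-i})\delta^{2m+1}\quad(i\ge1,\ i+m\le n-1).$$

**Step 2: the embeddings.** Apply the injective endomorphism $t\mapsto t^r$, $\delta\mapsto\delta/r$ of $R[\delta]$. With $\partial=d/dx$,
$$\Big(t\frac d{dt}\Big)^2=(x^2-4)\partial^2+x\partial,\qquad (t-t^{-1})\,t\frac d{dt}=(x^2-4)\partial .$$
Also $t^{ri}+t^{-ri}$ and $(t^{ri}-t^{-ri})/(t-t^{-1})$ are polynomials in $x$, of degrees $ri$ and $ri-1$. So the two kinds of terms become elements of $A_1$, of degrees $ri+2m$ and $ri+2m+1$ in $x$.

This defines rank two embeddings $\iota_r:A\to A_1$ for all $r\ge1$. For $r\ge3$ and $n\ge1$,
$$\begin{aligned}\iota_r(a)&=c'\big((x^2-4)^n\partial^{2n}+h(x)\partial^{2n-1}\big)+(\text{lower order})\\&=c''x^{rn}+(\text{lower degree in }x),\end{aligned}\tag{7}$$
where $c'c''\ne0$ and $\deg h\le2n-1$.

Put $j_2=\iota_1$. For $r\ge3$, let $j_r$ be $\iota_r$ followed by the automorphism $x\mapsto\partial$, $\partial\mapsto-x$. By (7), $j_r(a)$ has order $rn$ and constant leading coefficient.

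**Step 3: non-conjugacy.** Suppose $\varphi\in\operatorname{Aut}A_1$ sends $L=\iota_r(a)$ to $\iota_{r'}(a')$, where $r,r'\ge3$ and $a,a'$ have pole order $n\geq1$. Let $\alpha$ and $\beta$ be the orders of $\varphi(x)$ and $\varphi(\partial)$. Then $\alpha+\beta\ge1$.

By (7), $(\operatorname{ad}x)^{2n-1}L$ is a nonzero multiple of $2n(x^2-4)^n\partial+h(x)$. Its image under $\varphi$ has order $2n\alpha+\beta$. This image also equals $(\operatorname{ad}\varphi(x))^{2n-1}\varphi(L)$, which has order at most $2n+(2n-1)(\alpha-1)$. Hence $\alpha+\beta=1$.

If $\alpha=1$, then $\varphi(L)$ has order $rn>2n$, a contradiction. So $\alpha=0$, and the commutation relation gives
$$\varphi(x)=\mu x+\mu',\qquad \varphi(\partial)=\mu^{-1}\partial+p(x).$$
If $p\ne0$, the coefficient of $\partial^{2n-1}$ in $\varphi(L)$ has degree at least $2n$, contradicting (7). So $p=0$. Then $\varphi$ preserves the degree in $x$, and $r=r'$.

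Finally, a conjugacy between the two subalgebras induces an automorphism of $A$. Such an automorphism preserves the pole order of $a$, which equals $\dim A/aA$. ∎

**Lemma 7.** *If $\Gamma$ has positive geometric genus, all the ranks obtained above are true ranks.*

*Proof.* Embed $A$ in $A_1$ by Proposition 5 in case (P), or by $\iota_r$ in case (T). Its elements have even orders, and every large even order occurs.

Let $Z$ be the centralizer of a nonconstant element of $A$. It is commutative, and its elements of equal order have proportional leading coefficients [Am]. By [ML], a centralizer of rank one in $A_1$ embeds in $\mathbb C[z]$. By Lüroth's theorem, this is impossible for $Z$.

So all orders in $Z$ are even, and $\dim Z/A<\infty$. Thus $Z$ and $A$ have the same field of fractions. They therefore have the same rank after any automorphism of $A_1$. ∎

## 5. A period map

Let $(C,q)$ be a smooth pointed curve of genus $g\ge1$, and let $W=H^0(\omega_C(-q))\subset H^1(C,\mathbb C)$. Orthogonal complements refer to the cup product. For differentials of the second kind, this product is
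$$\langle\eta,\eta'\rangle=2\pi i\sum\operatorname{Res}\Big(\eta'\int\eta\Big).$$

The space $H^0(\omega_C(2q))$ has dimension $g+1$ and is orthogonal to $W$. It injects into $H^1(C,\mathbb C)$, because no function on $C$ has a single simple pole. Thus
$$H^0(\omega_C(2q))\cong W^\perp.\tag{8}$$
By Riemann's bilinear relations, $\ell=H^{1,0}\cap\overline W^{\perp}$ is a line, and $\ell\oplus\bar\ell=W^\perp\cap\overline W^\perp$.

Let $B$ be one of the following smooth connected varieties, with its family of pointed curves $(C_b,q_b)$:

- a component of the fine moduli space of pointed genus $g$ curves with level three structure;
- the space of distinct points $e_1,\dots,e_{2g+1}\in\mathbb C$, with the curves $w^2=\Pi(z)=\prod(z-e_j)$ marked at infinity.

Locally on $B$, a flat trivialization of cohomology gives a real analytic map
$$\beta:b\mapsto\ell_b\in\mathbb P^{2g-1}(\mathbb C).$$

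**Lemma 8.** *The map $\beta$ is a submersion on a dense open subset of $B$.*

*Proof.* By real analyticity and connectedness, it suffices to find one submersive point. It also suffices to treat the second family, since locally it is pulled back from the first.

Take real $e_1<\dots<e_{2g+1}$. Let $p_1$ be the real monic polynomial of degree $g$ for which $\int p_1\,dz/\sqrt{|\Pi|}$ vanishes over each of the $g$ intervals $(e_{2j-1},e_{2j})$. It exists because a real polynomial satisfying these conditions has a zero in each interval, and so vanishes if its degree is less than $g$. Define $p_2$ in the same way, using the intervals $(e_{2j},e_{2j+1})$. The zeros of $p_1$ and $p_2$ lie in disjoint intervals, so these polynomials are coprime.

The form $p_1dz/w$ has imaginary periods, and $p_2dz/w$ has real periods. By (8), both classes lie in $\ell\oplus\bar\ell$. Their difference is holomorphic and nonzero, so it spans $\ell$.

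Put $\omega_i=z^idz/w$. Then $\ell$ is orthogonal to $\omega_0,\dots,\omega_{g-1}$, and $\ell\oplus\bar\ell$ is orthogonal to $\omega_0,\dots,\omega_{g-2}$. If $\dot e\in\mathbb C^{2g+1}$ lies in $\ker d\beta$, the same orthogonality relations hold with $\omega_i$ replaced by its derivative
$$\dot\omega_i=\frac12\sum_j\frac{\dot e_j}{z-e_j}\,\omega_i .$$
For $\deg p\le g$ and $i\le g-1$, the residue formula for $\langle p\,dz/w,\dot\omega_i\rangle$ has no contribution at infinity. Up to a nonzero constant, it gives $\sum_j\dot e_j\,e_j^i\,p(e_j)/\Pi'(e_j)$. Therefore
$$\sum_j\frac{\dot e_j\,h(e_j)}{\Pi'(e_j)}=0\qquad\text{for all }h\in(p_1-p_2)\,\mathbb C[z]_{\le g-1}+p_1\,\mathbb C[z]_{\le g-2}.$$
By coprimality this sum of spaces is direct, so it equals $\mathbb C[z]_{\le2g-2}$. We obtain $2g-1$ independent complex linear conditions on $\dot e$. Hence $d\beta$ has real rank $4g-2$. ∎

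## 6. Proof of Theorem 1

In both cases (P) and (T), take $P=4X^3-16X$. The curve $Y^2=P(X)$ is an elliptic curve $E=\mathbb C/\Lambda$ with origin $o$, parametrized by $X=\wp(\theta)$, $Y=\wp'(\theta)$. The surfaces $S_\epsilon$, $\epsilon\in\mathbb C$, form a smooth quasi-projective family. Forgetting $K$ gives a morphism $S_0\to E$.

The form $d\theta\wedge dK$ has no zeros or poles on the affine part of $S_0$. Near $Q\cup D$ it is a unit times $du\wedge dk=du\wedge dv/u$. So $-Q$ is a canonical divisor of $S_0$.

A *tangential pair* on $(C,q)$ consists of a nonconstant map $\pi:C\to E$ with $\pi(q)=o$, and a rational function $K$ on $C$, such that:

- $K$ is regular outside $\pi^{-1}(o)$;
- $k=K+Y/X$ has a simple pole at $q$ and is regular at the other points of $\pi^{-1}(o)$.

Since $v=1+uk$, tangential pairs are the same as morphisms $\nu:C\to S_0$ with $\nu^*Q=q$ and nonconstant projection to $E$.

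**Lemma 9.** *Let $\pi:C\to E$ be nonconstant, with $\pi(q)=o$.*

*(i) The map $\pi$ extends to a tangential pair if and only if $\pi^*d\theta$ spans $\ell$. The function $K$ is then unique up to an additive constant.*

*(ii) The corresponding morphism $\nu$ is birational onto a curve $\Gamma_F$, where $F$ is a Du Val polynomial of weight $N=\deg\pi$.*

*Proof.* (i) The form $d(Y/X)-2\wp\,d\theta$ is regular at $o$. So the conditions on $K$ say that $dK+2\pi^*(\wp\,d\theta)$ has a double pole at $q$ and no other pole.

The classes of $d\theta$ and $\wp\,d\theta$ form a basis of $H^1(E,\mathbb C)$. In particular, $\pi^*(\wp\,d\theta)$ is not cohomologous to a holomorphic form. By (8), $K$ therefore exists if and only if $\pi^*H^1(E,\mathbb C)\subset W^\perp$. This is equivalent to $\pi^*d\bar\theta\in W^\perp$, that is, to $\pi^*d\theta\in\ell$.

Two choices of $K$ differ by a function with at most one simple pole, hence by a constant.

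(ii) The morphism $\nu$ is birational onto its image because $\deg\nu^*Q=1$. So the minimal polynomial $F$ of $K$ over $\mathbb C(E)$ has degree $N$. Its coefficients are regular on $E\setminus o$. Since $uK$ is regular above $o$, the coefficient of $K^{N-j}$ has a pole of order at most $j$ at $o$. Thus $F$ has weight $N$.

If $m$ is the multiplicity of $u^NF$ at $(0,1)$, then $1=\nu(C)\cdot Q=N-m$. So $F$ is a Du Val polynomial. ∎

**Proposition 10.** *In each of the cases (P) and (T), there is a dense set of $b\in B$ for which $(C_b,q_b)$ is the normalization of an integral admissible curve $(\Gamma,q)$ on some $S_\epsilon$ with $\epsilon\ne0$.*

*Proof.* **Step 1: starting points.** The lines spanned by classes in $H^1(C,\Lambda)$ are dense in $\mathbb P^{2g-1}$, because $\Lambda\otimes\mathbb Q$ is dense in $\mathbb C$. By Lemma 8, there is a dense set of $b_0\in B$ at which $\beta$ is a submersion and $\ell_{b_0}$ is spanned by a form with periods in $\Lambda$. It suffices to approximate each such $b_0$.

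Integrating this form from $q_{b_0}$ gives a map to $E$. By Lemma 9 it lifts to a morphism $\nu_0:C_{b_0}\to S_0$ with $\nu_0^*Q=q_{b_0}$.

**Step 2: a lower bound.** Consider the relative Hom scheme of triples $(b,\epsilon,\nu:C_b\to S_\epsilon)$. We use the standard estimate [Ko, II.1.7] for maps from a family of smooth projective curves to a smooth quasi-projective family. It says that the dimension at $\nu_0$ is at least the dimension of the base plus $\chi(\nu_0^*T_{S_0})$. Since $\deg\nu_0^*T_{S_0}=\deg\nu_0^*Q=1$, this bound is
$$(\dim B+1)+(3-2g).$$
The condition $\nu(q_b)\in Q$ is locally one equation. It defines a subscheme $\mathcal H$ with
$$\dim_{\nu_0}\mathcal H\ge\dim B+3-2g.$$
Near $\nu_0$ in $\mathcal H$, the divisor $\nu^*Q$ is effective of degree one, so it equals $q_b$.

**Step 3: an upper bound at $\epsilon=0$.** A point of $\mathcal H$ near $\nu_0$ with $\epsilon=0$ is a tangential pair $(\pi,K)$ on $C_b$. The periods of $\pi^*d\theta$ lie in the discrete group $\Lambda$, so its cohomology class is locally constant. Lemma 9(i) then gives $\beta(b)=\beta(b_0)$. Thus $b$ lies in a real submanifold of $B$ of real codimension $4g-2$.

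Given $b$, the fixed cohomology class determines $\pi$, and $\pi$ determines $K$ up to a constant. Therefore
$$\dim_{\nu_0}\big(\mathcal H\cap\{\epsilon=0\}\big)\le\dim B-(2g-1)+1=\dim B+2-2g.$$

This is smaller than the bound of Step 2. So there is a smooth connected curve $Z$ with a point $0$, and a morphism $Z\to\mathcal H$ sending $0$ to $\nu_0$, along which $\epsilon$ is not identically zero. Write $\nu_z$ for the map attached to $z\in Z$. After shrinking $Z$, each $\nu_z^*Q$ is the marked point. In particular, each $\nu_z$ is birational onto its image $\Gamma_z$, and $\Gamma_z\cdot Q=1$.

**Step 4: admissibility.** The union of the $\Gamma_z$ is an irreducible surface, proper over $Z$, in the smooth threefold $\bigcup_zS_{\epsilon(z)}$. With its reduced structure it is a Cartier divisor, flat over $Z$. Its fibres are divisors $m_z\Gamma_z$, with $m_z=1$ for general $z$. Their intersection number with $Q$ is constant, so $m_z=1$ for every $z$.

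Thus the $\Gamma_z$ form a proper flat family. The curve $\Gamma_0$ is admissible by Lemmas 9(ii) and 4(ii). By semicontinuity, so is $\Gamma_z$ for $z$ near $0$. For small $z\neq0$ we have $\epsilon(z)\ne0$, and $b(z)\to b_0$ as $z\to0$. ∎

For such a curve, $A=\mathcal O(\Gamma\setminus q)$ has finite codimension in $\mathcal O(C_b\setminus q_b)$. Case (P), with Proposition 5 and Lemma 7, gives Theorem 1(a). Case (T), with Proposition 6 and Lemma 7, gives Theorem 1(b). The two choices of $B$ give density in $\mathcal M_{g,1}$ and in $\mathrm{Hyp}_g$. ∎

## 7. The remaining proofs and an example

**Proof of Corollary 2.** Take $A\subset A_1$ as in Theorem 1(a). Its normalization $\tilde A=\mathcal O(C\setminus q)$ lies in the Weyl skew field. Let $\mathfrak c\subset A$ be the conductor, a nonzero ideal of $\tilde A$, and let $\mathcal D=\mathbb C(x)[\partial]$.

Right ideals of $\mathcal D$ are principal, so $\mathfrak c\mathcal D=G\mathcal D$ for some $G\ne0$. Then $\tilde AG\subset G\mathcal D$, that is, $G^{-1}\tilde AG\subset\mathcal D$. Conjugation preserves orders and leading coefficients. This proves (a).

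For (b), apply the same argument to the hyperelliptic family $B$ and the functions $z,w$. Then rescale $x$ to make the operators monic.

For (c), take $A$ as in Theorem 1(b), and choose $a,a'\in A$ with coprime positive pole orders. They generate $\mathbb C(C)$. Let $\Phi$ be their irreducible relation. By Proposition 6, the solutions $(j_r(a),j_r(a'))$, $r\ge3$, lie in distinct orbits. ∎

**Proof of Theorem 3.** Use case (P) if $r=2$ and case (T) if $r\ge3$. Consider the smooth curves $\Gamma_F\subset S_\epsilon$ with $N=g$. By Lemma 4, they have genus $g$ and are parametrized by a nonempty open subset of the affine space of triples $(\epsilon,P,c)$.

Our family is the part with $\epsilon\ne0$. Propositions 5 and 6 and Lemma 7 give the embeddings. This part is dense, and Brill–Noether generality is an open condition. So it suffices to find $g$ moduli, and one Brill–Noether general curve, among the members with $\epsilon=0$.

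Take $\epsilon=0$ and $P=4(X^2-4)(X-\mu)$, whose $j$-invariant varies with $\mu$. The parameters $(\mu,c)$ form a space of dimension $g+1$. A fixed pointed curve has only countably many pointed maps onto elliptic curves, up to isomorphism. Each such map determines $K$ up to a constant. So the map to $\mathcal M_{g,1}$ has fibres of dimension at most one, and its image has dimension at least $g$.

Now take $\mu=0$. The surface $S_0\setminus Q$ is the nontrivial $\mathcal O_E$-torsor, glued by $k=K-1/u$. It is the complement of the section $J_0$ of self-intersection zero in the ruled surface of the nonsplit extension of $\mathcal O_E$ by $\mathcal O_E$. Let $f_o$ be the fibre above $o$. The general member of $|gJ_0+f_o|$ is a smooth Brill–Noether general curve of genus $g$; see [FT, §2.1], which builds on [T].

Such a curve meets $J_0$ once, transversally, above $o$. It therefore carries a tangential pair of degree $g$. By Lemma 9(ii), it maps birationally onto some $\Gamma_F$ of arithmetic genus $g$. Since the genera agree, this map is an isomorphism. ∎

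**Example.** Let $H=\partial^2-4x^3$ and
$$L=H^4-48xH^2+\alpha(H^3-24xH)+\beta(H^2-8x)+\gamma H.$$
Take case (P) with the surface $Y^2=4X^3+K$, and write $\phi=\phi_1$. The connection is
$$\partial\psi=Y\psi+(x-X)\phi,\qquad \partial\phi=4(x^2+xX+X^2)\psi-Y\phi.$$
Hence $H\psi=K\psi+\phi$ and $H\phi=K\phi+(8x+4X)\psi$. Iterating gives $L\psi=a\psi+4F\phi$, where
$$a=(K^2+12X)^2+64KY+\alpha(K^3+12KX+16Y)+\beta(K^2+4X)+\gamma K,$$
$$4F=4(K^3-12KX-8Y)+3\alpha(K^2-4X)+2\beta K+\gamma .$$
Here $F$ is the general Du Val polynomial of weight three, and $L=L_a$ on $\Gamma_F$. For general $\alpha,\beta,\gamma$, the centralizer of $L$ in $A_1$ is therefore $\mathcal O(\Gamma_F\setminus q)$, with $\Gamma_F$ smooth of genus three. This curve is not hyperelliptic, since $K$ has degree three on it.
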